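\documentclass{article}

\usepackage{amsmath, amssymb, amsthm}

\title{\bf Veech groups of pseudo-Anosov maps in genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}

\newcommand{\cx}{{\mathbb C}}
\newcommand{\disk}{{\mathbb D}}
\newcommand{\half}{{\mathbb H}}
\newcommand{\ratls}{{\mathbb Q}}
\newcommand{\reals}{{\mathbb R}}
\newcommand{\zed}{{\mathbb Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SLtwoR}{\SL_2\reals}
\newcommand{\Hodd}{\Omega\mathcal{M}_3(4)^{\rm odd}}
\newcommand{\domed}{\prec}
\newcommand{\comp}{\asymp}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
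\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\maketitle

\begin{abstract}
  We show that the Veech group of every pseudo-Anosov map of a closed genus two surface has the whole circle as its limit set, whether or
  not the invariant foliations are orientable.  The group is therefore a lattice or is infinitely generated.  The same holds in every
  Teichm\"uller space of dimension at most three, and for the nonhyperelliptic genus three forms with a single zero.  In these spaces, we
  characterize by their periods the Teichm\"uller disks which are stabilized by a pseudo-Anosov map.  It follows that the Veech group of
  the Arnoux-Yoccoz surface is infinitely generated, and that every real cubic field is a trace field in genus two.
\end{abstract}

\tableofcontents

\section{Introduction}
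\label{sec:introduction}

Let $P=P(x,y)$ be the billiard table formed by standing three rectangles side by side on a horizontal line, the $i$th having width $x_i$ and
height $y_i$.  When the heights are distinct, $P$ has six convex corners and two reflex corners, and it unfolds to a translation surface of
genus three.  The derivatives of the orientation-preserving affine automorphisms of this surface form a Fuchsian group $\Gamma(P)$, its
\emph{Veech group}.  The fixed points of hyperbolic elements of $\Gamma(P)$ are directions in which the billiard flow is self-similar.

Here is a concrete case of our results.

\begin{theorem}
  \label{thm:table}
  Suppose that $(x_1,x_2,x_3)$ is a basis of a cubic field $K\subset\reals$, and that $(y_1,y_2,y_3)$ is a multiple of the dual basis for
  the trace form.  Then the limit set of $\Gamma(P)$ is the whole circle.  If $K$ is not totally real, then $\Gamma(P)$ is infinitely
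  generated and has no parabolic elements.
\end{theorem}

\begin{remark}
  One such table has $x=(1,\sqrt[3]{2},\sqrt[3]{4})$ and $y=(\sqrt[3]{4},\sqrt[3]{2},1)$.  The proof is by counting, and it does not exhibit
  any element of the group.
\end{remark}

\paragraph{Teichm\"uller disks.}

Let $q$ be a nonzero, integrable, holomorphic quadratic differential on a Riemann surface of genus $g$ with $n$ punctures.  It generates an
isometrically embedded disk $\disk$ in Teichm\"uller space.  The stabilizer of $\disk$ in the mapping class group acts on it through a
Fuchsian group $\Gamma(q)$, the Veech group of $q$.  Every pseudo-Anosov map stabilizes a unique such disk and acts on it as a hyperbolic
element.

It is a long-standing problem to determine what else can stabilize the disk of a pseudo-Anosov map.  In particular, it is asked in
\cite{hmsz} which Fuchsian groups are Veech groups, and whether a cyclic hyperbolic group can occur.  The main result of this paper rules out
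such groups, and all nonelementary groups of the second kind, in Teichm\"uller spaces of dimension at most three.

\begin{theorem}
  \label{thm:main}
  If $1\leq 3g-3+n\leq 3$, then the limit set of $\Gamma(q)$ is empty, a single point, or the whole circle.  In particular, the Veech group
  of every pseudo-Anosov map of a closed genus two surface is either a lattice or infinitely generated.
\end{theorem}

McMullen \cite{mcminfinite} proved this for squares of Abelian differentials in genus two.  These are the differentials with orientable
foliations, and they form a proper subvariety.  The principal case of Theorem~\ref{thm:main} is that of the open stratum, where $q$ has four
simple zeros.

\paragraph{Formal eigenforms.}

We can also say exactly when the third alternative occurs.  Let $(X,\omega)$ be the orientation cover of $q$, and let $V$ be the rational
cohomology group of $X$ whose complexification gives period coordinates on the stratum of $q$ (see \S\ref{sec:background}).  The classes
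$\RE\omega$ and $\IM\omega$ span a plane $\Pi\subset V_\reals$.

\begin{definition}
  The differential $q$ is a \emph{formal eigenform} if $\Pi$ is defined over a number field, and its distinct Galois conjugates are pairwise
  orthogonal for the intersection form.  The \emph{field} of $q$ is the smallest field of definition $K\subset\reals$ of $\Pi$.
\end{definition}

Let $\Hodd$ be the space of Abelian differentials with a single zero on nonhyperelliptic curves of genus three.  We write $d$ for the metric
of curvature $-1$ on $\disk$.

\begin{theorem}
  \label{thm:equivalence}
  Suppose that $1\leq 3g-3+n\leq 3$, or that $q$ is the square of a form in $\Hodd$.  The following are equivalent:
  \begin{enumerate}
  \item $\Gamma(q)$ contains a hyperbolic element.
  \item $q$ is a formal eigenform.
  \item The limit set of $\Gamma(q)$ is the whole circle.
  \end{enumerate}
  When these hold, the field of $q$ is the trace field of $\Gamma(q)$, and
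  \begin{equation*}
    \sum_{\gamma\in\Gamma(q)} e^{-d(0,\gamma 0)/2}=\infty.
  \end{equation*}
\end{theorem}

A Fuchsian group without hyperbolic elements has at most one limit point, so this contains Theorem~\ref{thm:main}.  The divergence of the
series shows that the critical exponent of $\Gamma(q)$ is at least $1/2$.

Formal eigenforms are easy to write down, so Theorem~\ref{thm:equivalence} is also an existence theorem for pseudo-Anosov maps.  Recall that
the trace field of a pseudo-Anosov map with stretch factor $\lambda$ is $\ratls(\lambda+\lambda^{-1})$.  In \S\ref{sec:applications} we
deduce:

\begin{cor}
  \label{cor:fields}
  A number field $K\subset\reals$ is the trace field of a pseudo-Anosov map of the closed genus two surface if and only if
  $[K:\ratls]\leq 3$.  Each such field is also the trace field of a pseudo-Anosov map in genus three with orientable foliations.
\end{cor}

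\begin{cor}
  \label{cor:AY}
  The Veech group of the genus three Arnoux-Yoccoz surface is infinitely generated, and its limit set is the whole circle.
\end{cor}

\paragraph{Outline of proof of Theorem~\ref{thm:equivalence}.}

The substance of the theorem is that (2) implies (3).  We describe the main case, where $V$ is a symplectic space of dimension six.  Write
$\Gamma=\Gamma(q)$.

\begin{enumerate}
\item For Abelian differentials in genus two, a formal eigenform with quadratic field is an eigenform for real multiplication.  It then lies
  in a closed invariant locus of finite volume; these volumes were computed by Bainbridge \cite{bainbridge}.  When $V$ is symplectic of
  dimension six, the orbit of a formal eigenform can be dense in its stratum.  What survives is an estimate for the growth of volume.  Let
  $N(z)$ measure how much the Hodge norm on $\Lambda^2\Pi^\perp$ changes between $0$ and $z\in\disk$.  We show in \S\ref{sec:eigenforms}
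  that the points with $N(z)^3\leq T$ which lie over a fixed compact subset of the stratum fill at most $O(T)$ unit balls of
  $\Gamma\backslash\disk$.
\item The circle of radius $2t$ in $\disk$ has length comparable to $e^{2t}$.  If $\Gamma$ had a domain of discontinuity, then a definite
  fraction of this circle would map to $\Gamma\backslash\disk$ with bounded multiplicity.  On that part of the circle, $N^3$ could only
  rarely be much smaller than $e^{2t}$.  The required inequality is in \S\ref{sec:circles}.
\item Typically $N$ grows like $e^{(\lambda_2+\lambda_3)t}$, where the $\lambda_i$ are Lyapunov exponents.  For the open stratum in genus
  two, $\lambda_2+\lambda_3=2/3$ by \cite{ekz}, so the two growth rates are equal and the exponents decide nothing.  In
  \S\ref{sec:determinant} we use instead a holomorphic function $J$ on $\disk$, which satisfies $N^3|J|^3=O(e^{2t})$ over compact sets.  We
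  show that $J$ has a finite, nonzero boundary value almost nowhere.
\item In \S\ref{sec:proof} we show that a domain of discontinuity would put $J$ in a Hardy class near an arc of the circle.  Then $J$ would
  have finite, nonzero boundary values on a set of positive measure, a contradiction.
\end{enumerate}

\paragraph{Notation.}

We write $x\domed y$ if $x\leq Cy$ for a positive constant $C$, and $x\comp y$ if $x\domed y\domed x$.  Unless we say otherwise, constants
may depend on $q$.  The Lebesgue measure of a subset $\Theta$ of the circle is $|\Theta|$.  We set
\begin{equation*}
  a_t=\begin{pmatrix} e^t&0\\0&e^{-t}\end{pmatrix},\quad
  u_s=\begin{pmatrix} 1&s\\0&1\end{pmatrix},\quad\text{and}\quad
  r_\theta=\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}.
\end{equation*}

\paragraph{Notes and references.}

Veech groups were introduced in \cite{veech}.  The first infinitely generated examples are due to McMullen \cite{mcminfinite} and to Hubert
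and Schmidt \cite{hs}, and Lanneau and Nguyen \cite{ln} extended McMullen's results to Prym eigenforms.  These arguments produce a dense set
of parabolic fixed points.  They overlap with the easier part of Theorem~\ref{thm:equivalence}, which concerns strata of dimension at most
five.  They cannot reach the general case, since Hubert and Lanneau \cite{hl} showed that a Veech group with a hyperbolic element has no
parabolics unless its trace field is totally real.

The Arnoux-Yoccoz surface \cite{ay} is the standard example without parabolics.  Hubert, Lanneau, and M\"oller \cite{hlm} found a second
pseudo-Anosov map stabilizing its disk, so its Veech group was known to be nonelementary.  That (1) implies (2) in
Theorem~\ref{thm:equivalence} is essentially contained in \cite{ks} and \cite{mcmbild}.  Formal eigenforms are closely related to the
algebraically periodic surfaces of Calta and Smillie \cite{cs}.

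Forcing exact coincidences by bounding Galois conjugates is an old idea, used for instance by Garsia \cite{garsia} for Bernoulli
convolutions.  The function $J$ is built from the expansions of holomorphic forms at the zeros of $\omega$.  These expansions were used by Yu
and Zuo \cite{yz} to compute sums of Lyapunov exponents, following work of Chen and M\"oller \cite{cm}.  Our dynamical inputs are the
nondivergence theorem of Minsky and Weiss \cite{mw} and the genericity theorem of Chaika and Eskin \cite{ce}, which rests on the work of
Eskin, Mirzakhani, and Mohammadi.

We do not decide whether cyclic hyperbolic Veech groups exist in larger Teichm\"uller spaces.  The remark at the end of \S\ref{sec:proof}
shows where the argument stops.

\section{Quadratic differentials}
\label{sec:background}

This section fixes our conventions for strata and Teichm\"uller disks and states the facts about the Teichm\"uller flow that we will use.

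\paragraph{Orientation covers.}

If $q=\omega^2$ for an Abelian differential $\omega$, let $X$ be the underlying compact surface.  Otherwise, let $X$ be the branched double
cover on which $q$ becomes a square $\omega^2$.  Let $\Sigma\subset X$ be the set of points over the zeros and punctures.  In the first case,
put $V=H^1(X,\Sigma;\ratls)$.  In the second, let $V$ be the $(-1)$-eigenspace of the covering involution on this group.

Let $W$ be the image of $V$ in $H^1(X;\ratls)$, and let $R$ be the kernel of $V\to W$.  The intersection form is nondegenerate on $W$, and we
pull it back to $V$.  We write
\begin{equation*}
  \dim W=2k\quad\text{and}\quad\dim R=r.
\end{equation*}
The form is nondegenerate on $\Pi$, so $V_\reals=\Pi\oplus E$, where $E=\Pi^\perp$ contains $R_\reals$.

Consider the space of all $(X,\omega)$ which arise in this way from the stratum of $q$, together with a labeling of $\Sigma$ and a level
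three structure.  Let $\cM$ be a component containing our surface, which we denote simply by $X$.  Then $\cM$ is a complex manifold with an
action of ${\rm GL}_2^+\reals$, the class of $\omega$ gives local coordinates in $V_\cx$, and the local system $R$ is constant.  We assume
that $X$ lies in the unit area locus $\cM_1$.

For $Y\in\cM_1$, let $\ell(Y)$ be the length of the shortest saddle connection with endpoints in $\Sigma$.  The function $\ell$ is bounded,
and the sets $\{\ell\geq\epsilon\}$ are compact.

\paragraph{The two cases.}

The stratum of $q$ has dimension $2k+r$.  This is at most $6g-6+2n$, with equality only for the \emph{principal stratum}, where the zeros are
simple and every puncture is a pole.  In the principal stratum the involution fixes $\Sigma$ pointwise, so $r=0$.  Under the hypotheses of
Theorem~\ref{thm:equivalence}, we are therefore in one of two cases:
\begin{itemize}
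\item The \emph{small case}: $2k+r\leq 5$.
\item The \emph{rank three case}: $k=3$ and $r=0$.  The strata which occur are $\Hodd$ and the principal strata with $(g,n)=(0,6)$, $(1,3)$,
  or $(2,0)$.
\end{itemize}

\paragraph{The disk.}

We identify $\disk$ with the unit disk, letting $z$ correspond to the complex structure $X_z$ for which
\begin{equation*}
  \omega_z=\omega+z\overline{\omega}
\end{equation*}
is holomorphic.  This is a holomorphic family, and $\omega_z$ has area $1-|z|^2$.  The form of $a_tr_\theta X$ is a multiple of $\omega_z$,
where
\begin{equation*}
  z=e^{-2i\theta}\tanh t,
\end{equation*}
and $d(0,z)=2t$ for $t\geq0$.  We say that $a_tr_\theta X$ and its rotations \emph{lie over} $z$, and we write $\ell(z)$ for their common
value of $\ell$.  If one point of $\cM_1$ lies over both $z$ and $z'$, then $z'\in\Gamma z$.

All surfaces in the orbit of $X$ have the same underlying topological surface.  We use this to identify their cohomology groups.  The
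subspaces $\Pi$ and $E$ are then constant along the orbit.

\paragraph{Norms.}

Let $\|\cdot\|_Y$ be the Hodge norm on $W$ at $Y\in\cM_1$.  By \cite[\S2]{forni}, a nonzero class $c\in W_\reals$ satisfies
\begin{equation}
  \label{eq:forni}
  \left|\frac{d}{dt}\log\|c\|_{a_tY}\right|\leq 1.
\end{equation}
If $c$ is orthogonal to the plane $\Pi$ of $Y$, then on each compact subset of $\cM_1$ the bound improves to a constant less than one.

On $V_\reals$ we use the norm
\begin{equation*}
  |c|_Y=\sup_\gamma\frac{|c(\gamma)|}{\operatorname{length}_Y(\gamma)},
\end{equation*}
where $\gamma$ runs over saddle connections.  It depends continuously on $Y$ by \cite{agy}, and it changes by a factor of at most $e^{|t|}$
under $a_t$.

\paragraph{Recurrence.}

We need the following form of quantitative nondivergence.

\begin{lemma}
  \label{lem:nondivergence}
  There are $C,\kappa>0$, depending only on $\cM$, such that if $Y\in\cM_1$, $t\geq0$, and $e^t\ell(Y)\geq1$, then for every $\epsilon>0$,
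  \begin{equation*}
    |\{\theta:\ell(a_tr_\theta Y)<\epsilon\}|\leq C\epsilon^\kappa.
  \end{equation*}
\end{lemma}

\begin{proof}
  By \cite[Theorem~6.3]{mw}, if each saddle connection has length at least $1$ somewhere on a horocycle arc, then the proportion of the arc
  on which $\ell<\epsilon$ is $O(\epsilon^\kappa)$, with constants depending only on the topology.  This applies to the arc
  $\{a_tu_sY:|s|\leq1\}$, because a vector $(x,y)$ has length at least $e^t(|x|+|y|)$ at one of its endpoints.  For $|\theta|\leq\pi/4$, we
  have $a_tr_\theta=b\,a_tu_{-\tan\theta}$ with $b$ in a fixed compact set of lower-triangular matrices.  This proves the estimate on a
  quarter of the circle, and we rotate $Y$ to obtain the rest.
\end{proof}

Chaika and Eskin proved that for any translation surface, the geodesic ray in almost every direction equidistributes in the orbit closure.
We only use the following consequence.

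\begin{theorem}[{\cite[Theorem~1.1]{ce}}]
  \label{thm:ce}
  Let $X$ be a unit area point of a stratum of Abelian differentials.  For almost every $\theta$, the ray $a_tr_\theta X$ accumulates as
  $t\to\infty$ at every point of $\SLtwoR\cdot X$.
\end{theorem}

\section{Formal eigenforms}
\label{sec:eigenforms}

In this section, we bound the growth of $\Gamma\backslash\disk$ when $q$ is a formal eigenform.  This is the only place where arithmetic
enters the proof.

If $q$ is a formal eigenform with field $K$, then the conjugates $\Pi^\sigma\subset V_\cx$ are indexed by the embeddings
$\sigma\colon K\to\cx$.  They are orthogonal symplectic planes, so their sum is direct, and
\begin{equation}
  \label{eq:degree}
  [K:\ratls]\leq k.
\end{equation}

\begin{prop}
  \label{prop:pAeigenform}
  If $\Gamma$ contains a hyperbolic element with eigenvalues $\lambda^{\pm1}$, then $q$ is a formal eigenform with field
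  $\ratls(\lambda+\lambda^{-1})$.
\end{prop}

\begin{proof}
  Lift the corresponding affine map to $X$, and let $f$ be its action on $V$.  Choose the sign of $\lambda$ so that $f$ has eigenvalues
  $\lambda^{\pm1}$ on $\Pi$.  These are simple eigenvalues on $H^1(X;\reals)$ by \cite[Theorem~5.3]{mcmbild}, and $f$ has finite order on
  $R$.  Thus $\Pi$ is the full eigenspace of $f+f^{-1}$ with eigenvalue $\lambda+\lambda^{-1}$.  This operator is rational, so the conjugates
  of $\Pi$ are the eigenspaces for the conjugate eigenvalues.  It is self-adjoint, so they are orthogonal.
\end{proof}

\paragraph{Heights.}

We define a function $h$ on $\disk$ as follows.

In the rank three case, $E$ is a four-dimensional symplectic space.  The identity map from $(E,\|\cdot\|_X)$ to $(E,\|\cdot\|_{X_z})$ has
singular values $e^{\pm s_1}$ and $e^{\pm s_2}$, with $s_i\geq0$.  Put
\begin{equation*}
  N(z)=\cosh s_1\cosh s_2\quad\text{and}\quad h(z)=N(z)^3.
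\end{equation*}
The induced map on $\Lambda^2E$ and its inverse both have norm $e^{s_1+s_2}$, and
\begin{equation}
  \label{eq:Nnorm}
  1\leq N(z)\leq e^{s_1+s_2}\leq 4N(z).
\end{equation}

In the small case, let $M(z)$ be the norm of the identity map from $(E,|\cdot|_Y)$ to $(E,|\cdot|_X)$, where $Y$ lies over $z$.  Put
$h(z)=M(z)^2$.

\begin{theorem}
  \label{thm:growth}
  Let $q$ be a formal eigenform.  For $0<\epsilon\leq1$ and $T\geq1$, the image in $\Gamma\backslash\disk$ of
  \begin{equation*}
    \{z\in\disk:\ell(z)\geq\epsilon\text{ and }h(z)\leq T\}
  \end{equation*}
  is covered by at most $C(\epsilon)T$ balls of radius one.  In the rank three case, we may take $C(\epsilon)\domed\epsilon^{-8}$.
\end{theorem}

We will deduce this from a count of integer points in a homogeneous space.

\paragraph{The homogeneous space.}

Let $G\cong\Sp(W)\ltimes\Hom(W,R)$ be the group of automorphisms of $V$ which preserve the intersection form and fix $R$ pointwise.  The
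monodromy of $V$ lies in $G_\zed$, the stabilizer of the integral classes.

Let $H\subset G$ be the subgroup which preserves each $\Pi^\sigma$.  It is defined over $\ratls$, since the Galois group permutes these
planes.  Over $\cx$,
\begin{equation*}
  H\cong\prod_\sigma\SL(\Pi^\sigma)\times\bigl(\Sp(W')\ltimes\Hom(W',R)\bigr),
\end{equation*}
where $W'\subset W$ is the orthogonal complement of the images of the $\Pi^\sigma$.  This group is connected and has no nontrivial
characters.  By the theorem of Borel and Harish-Chandra \cite{bhc}, $H_\zed$ is a lattice in $H_\reals$.  When $K$ is totally real of degree
$k$, this amounts to the finiteness of the volume of a Hilbert modular variety.

Give $G_\reals/H_\reals$ an invariant measure, and let $o$ be the identity coset.

\begin{lemma}
  \label{lem:meanvalue}
  Fix a compact neighborhood $O$ of the identity in $G_\reals$.  For every compact set $B\subset G_\reals/H_\reals$,
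  \begin{equation*}
    \#(G_\zed o\cap B)\domed\vol(OB).
  \end{equation*}
\end{lemma}

\begin{proof}
  Unfolding the integral gives
  \begin{equation*}
    \int_{G_\reals/G_\zed}\#(gG_\zed o\cap OB)\,dg=\vol(H_\reals/H_\zed)\vol(OB).
  \end{equation*}
  On the image of $O$, which has positive measure, the integrand is at least $\#(G_\zed o\cap B)$.
\end{proof}

The group $G_\reals$ acts transitively on the symplectic planes in $V_\reals$.  The stabilizer of $\Pi$ is $\SL(\Pi)\times G_E$, where $G_E$
fixes $\Pi$ pointwise and is regarded as a group of automorphisms of $E$.  This stabilizer contains $H_\reals$, which in turn contains
$\SL(\Pi)$.  Fix a Euclidean norm on $V_\reals$.  For $A\in G_E$, put $h(A)=\|\Lambda^2A\|^3$ in the rank three case, and
$h(A)=\|A^{-1}\|^2$ in the small case.  Let
\begin{equation*}
  B_T=\{Ao:A\in G_E\text{ and }h(A)\leq T\}.
\end{equation*}

\begin{lemma}
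  \label{lem:volume}
  For each compact set $O\subset G_\reals$, we have $\vol(OB_T)\domed T$ for $T\geq1$, with a constant depending on $O$.
\end{lemma}

\begin{proof}
  The space $G_\reals/H_\reals$ fibers over the space of symplectic planes, with fiber $F=G_Eo$.  All the groups involved are unimodular, so
  volumes are computed by integrating the invariant measures of the fibers.  The set $OB_T$ lies over the compact set $O\Pi$.  If
  $c,c'\in O$ and $c\Pi=c'\Pi$, then $c^{-1}c'$ lies in a fixed compact subset of $\SL(\Pi)\times G_E$.  Hence the part of $OB_T$ over $c\Pi$
  is contained in $cB_{CT}$, for a constant $C$.  It is therefore enough to show that $B_T$ has measure $O(T)$ in $F$.

  If $K=\ratls$, or if $(k,r)=(2,0)$, then $F$ is a point.  By \eqref{eq:degree}, two possibilities remain.

  Suppose $(k,r)=(2,1)$ and $K$ is quadratic, and let $\Pi'$ be the other conjugate of $\Pi$.  Then $E=\Pi'\oplus R_\reals$, and $F$ is the
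  set of complements of $R_\reals$ in $E$.  Viewing these as graphs identifies $F$ with $\Hom(\Pi',R_\reals)\cong\reals^2$, with Lebesgue
  measure.  The plane $A\Pi'$ is the graph of $-\pi_R\circ A^{-1}|_{\Pi'}$, where $\pi_R$ is the projection to $R_\reals$.  Thus $B_T$ lies
  in a disk of radius $O(T^{1/2})$.

  Suppose $(k,r)=(3,0)$ and $K\neq\ratls$.  Let $\Pi'\subset E_\cx$ be a conjugate of $\Pi$, and let $\Pi''$ be its orthogonal complement in
  $E_\cx$.  Every conjugate of $\Pi$ is one of $\Pi$, $\Pi'$, and $\Pi''$.  Complex conjugation either preserves or exchanges $\Pi'$ and
  $\Pi''$.  Let $b'\in\Lambda^2\Pi'$ and $b''\in\Lambda^2\Pi''$ be the bivectors on which the intersection form takes the value one.  Then
  one of $b'-b''$ and $i(b'-b'')$ is real, and we call it $v$.

  The vector $v$ lies in the five-dimensional space $\Lambda^2_0E$ of bivectors annihilated by the intersection form.  The group
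  $G_E=\Sp(E)$ acts on this space as the identity component of the orthogonal group of the quadratic form $Q(x)=x\wedge x$, and
  $Q(v)\neq0$.  Since $b'+b''$ is invariant under $\Sp(E)$, the stabilizer of $v$ is exactly $G_E\cap H_\reals$.  So $F$ is the orbit of $v$
  in the quadric $\{Q=Q(v)\}\subset\reals^5$, and its invariant measure is $dx/dQ$.  The part of this quadric in the ball of radius
  $\rho\geq1$ has measure $O(\rho^3)$.  Since $B_T$ lies in a ball of radius $O(T^{1/3})$, the lemma follows.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:growth}.}

First fix $\epsilon$, and let all constants depend on it.  Cover $\{\ell\geq\epsilon\}$ by finitely many small, relatively compact period
charts $U\subset\cM_1$.  Over each $U$, identify the local system with $V$ by parallel transport along a fixed path from $X$.  Two nearby
unimodular bases of one plane differ by a matrix near the identity.  We may therefore take the charts so small that the following hold:
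\begin{itemize}
\item The planes spanned by the real and imaginary parts of the forms in $U$ make up a relatively compact set of symplectic planes.
\item Two points of $U$ with the same plane differ by an element of a fixed compact subset of $\SLtwoR$.
\end{itemize}

Suppose that $gX\in U$ lies over $z$, and that $h(z)\leq T$.  Transporting along the orbit from $X$ to $gX$ and then applying the chart
gives an element $m_g\in G_\zed$.  In the chart, the plane of $gX$ is $m_g\Pi$.  By the first property, we can write
\begin{equation*}
  m_g=c\cdot(A_0,A),\quad (A_0,A)\in\SL(\Pi)\times G_E,
\end{equation*}
with $c$ in a fixed compact set $O$.  For $x\in E$, the Euclidean norm of $Ax$ is comparable to that of $m_gx$.  This is in turn comparable
to $|x|_{gX}$, and also to $\|x\|_{gX}$ when $r=0$.  Hence $h(A)\comp h(z)$, and
\begin{equation*}
  m_go\in G_\zed o\cap OB_{CT}.
\end{equation*}
By Lemmas~\ref{lem:meanvalue} and \ref{lem:volume}, there are $O(T)$ possibilities for $m_go$.

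If $gX$ and $g'X$ both lie in $U$ and $m_go=m_{g'}o$, then $m_g\Pi=m_{g'}\Pi$.  By the second property, the corresponding points of
$\Gamma\backslash\disk$ are a bounded distance apart.  This proves the first statement.

Now assume that we are in the rank three case, and let $\epsilon$ vary.  By Lemma~\ref{lem:nondivergence}, there is a fixed $\epsilon_0>0$
such that each $z$ with $\ell(z)\geq\epsilon$ is at distance $2\log(1/\epsilon)$ from some $z'$ with $\ell(z')\geq\epsilon_0$.  By
\eqref{eq:forni} and \eqref{eq:Nnorm}, we have $N(z')\leq4\epsilon^{-2}N(z)$.  By the first statement, the images of the points $z'$ are
covered by $O(\epsilon^{-6}T)$ unit balls.  A hyperbolic ball of radius $1+2\log(1/\epsilon)$ is covered by $O(\epsilon^{-2})$ unit balls,
which gives the second statement.
\qed

\section{Large circles}
\label{sec:circles}

We now compare the size of a subset of a large circle in $\disk$ with the size of its image in $\Gamma\backslash\disk$.  Together with
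Theorem~\ref{thm:growth}, this is already enough for the small case.

By an \emph{arc} we mean a closed interval $I\subset\partial\disk$ of positive length, possibly the whole circle.  Its \emph{sector} is the
union of the radii which end in $I$.  Let $\Gamma_I$ be the set of $\gamma\in\Gamma$ which move some point of this sector to within distance
two of the sector, and define
\begin{equation*}
  S(I)=\sum_{\gamma\in\Gamma_I}e^{-d(0,\gamma0)/2}.
\end{equation*}

\begin{lemma}
  \label{lem:reduction}
  If $S(I)=\infty$ for every arc $I$, then the limit set of $\Gamma$ is $\partial\disk$, and the series in Theorem~\ref{thm:equivalence}
  diverges.
\end{lemma}

\begin{proof}
  The group $\Gamma$ acts properly discontinuously on the complement of its limit set in $\overline{\disk}$.  If $I$ misses the limit set,
  then the set of points within distance two of its sector is relatively compact in this complement, so $\Gamma_I$ is finite.  The second
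  claim is immediate.
\end{proof}

\begin{lemma}
  \label{lem:pigeonhole}
  Let $t\geq1$, and let $\Theta\subset I$ be measurable.  Suppose that the image of $\{\zeta\tanh t:\zeta\in\Theta\}$ in
  $\Gamma\backslash\disk$ is covered by $\nu$ balls of radius one.  Then
  \begin{equation*}
    |\Theta|^2\domed\nu e^{-2t}S(I),
  \end{equation*}
  with an absolute constant.
\end{lemma}

\begin{proof}
  Write $z_\zeta=\zeta\tanh t$.  For $\gamma\in\Gamma$, let
  \begin{equation*}
    D_\gamma=\{(\zeta,\zeta')\in I^2:d(\gamma z_\zeta,z_{\zeta'})\leq2\}.
  \end{equation*}
  This is empty unless $\gamma\in\Gamma_I$.  Partition $\Theta$ into sets $\Theta_1,\dots,\Theta_\nu$ according to the balls.  Each
  $\Theta_i\times\Theta_i$ is contained in $\bigcup D_\gamma$, so by the Cauchy-Schwarz inequality,
  \begin{equation*}
    |\Theta|^2\leq\nu\sum_i|\Theta_i|^2\leq\nu\sum_{\gamma\in\Gamma_I}|D_\gamma|.
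  \end{equation*}

  It remains to show that $|D_\gamma|\domed e^{-2t}e^{-L/2}$, where $L=d(0,\gamma0)$.  Let $(\zeta,\zeta')\in D_\gamma$.  Then
  $d(z_\zeta,\gamma^{-1}0)\leq2t+2$.  Suppose $L\geq1$, and let $\phi$ be the angle at $0$ between $z_\zeta$ and $\gamma^{-1}0$.  The law of
  cosines gives
  \begin{equation*}
    (1-\cos\phi)\sinh 2t\,\sinh L\leq\cosh(2t+2).
  \end{equation*}
  So $\zeta$ is confined to a set of measure $O(e^{-L/2})$, and this is trivially true if $L<1$.  Once $\zeta$ is given, $z_{\zeta'}$ lies in
  a given ball of radius two, which confines $\zeta'$ to a set of measure $O(e^{-2t})$.
\end{proof}

\paragraph{The small case.}

Here the height grows more slowly than the length of the circle.

\begin{lemma}
  \label{lem:slow}
  In the small case, fix $\zeta\in\partial\disk$ and $\epsilon>0$.  Then $M(\zeta\tanh t)=o(e^t)$ as $t\to\infty$ through the times at which
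  $\ell(\zeta\tanh t)\geq\epsilon$.
\end{lemma}

\begin{proof}
  Let $Y_t=a_tr_\theta X$ lie over $\zeta\tanh t$.  If the lemma fails, there are times $t_j\to\infty$ with $\ell(Y_{t_j})\geq\epsilon$, and
  classes $c_j\in E$ with
  \begin{equation*}
    |c_j|_X=1\quad\text{and}\quad|c_j|_{Y_{t_j}}\leq Ce^{-t_j}.
  \end{equation*}
  We may assume that $c_j\to c\neq0$.

  The image of $c_j$ in $W_\reals$ has Hodge norm $O(e^{-t_j})$ at $Y_{t_j}$.  The ray spends an infinite amount of time in the compact set
  $\{\ell\geq\epsilon/2\}$.  By the improved form of \eqref{eq:forni}, the Hodge norm of this image at $X$ therefore tends to zero.  Thus
  $c\in R_\reals$.

  For $0\leq s\leq t_j$ we have $|c_j|_{Y_s}\leq Ce^{-s}$, and so $|c|_{Y_s}\leq Ce^{-s}$ for all $s\geq0$.  But $c$ is a nonzero constant
  section of $R_\reals$, so its norm is bounded below on $\{\ell\geq\epsilon\}$.  This is a contradiction.
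\end{proof}

\begin{prop}
  \label{prop:small}
  If $q$ is a formal eigenform in the small case, then $S(I)=\infty$ for every arc $I$.
\end{prop}

\begin{proof}
  By Lemma~\ref{lem:nondivergence}, we can fix $\epsilon$ so that for all large $t$, we have $\ell(\zeta\tanh t)\geq\epsilon$ on at least
  three quarters of $I$.  Let $\delta>0$.  By Lemma~\ref{lem:slow} and dominated convergence, the set
  \begin{equation*}
    \Theta=\{\zeta\in I:\ell(\zeta\tanh t)\geq\epsilon\text{ and }h(\zeta\tanh t)\leq\delta e^{2t}\}
  \end{equation*}
  has measure at least $|I|/2$ once $t$ is large.  Theorem~\ref{thm:growth} and Lemma~\ref{lem:pigeonhole} then give
  $|I|^2\domed C(\epsilon)\,\delta\,S(I)$.  As $\delta$ is arbitrary, $S(I)=\infty$.
\end{proof}

\section{A holomorphic determinant}
\label{sec:determinant}

From now on $k=3$ and $r=0$.  In this section, we construct a holomorphic function on $\disk$ which controls $N$, and we study its boundary
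behavior.  We do not assume here that $q$ is a formal eigenform.

\paragraph{Admissible pairs.}

Let $(Y,\eta)\in\cM$, and let $p$ be a zero of $\eta$ of order $m$.  There is a coordinate $u$ centered at $p$, unique up to an $(m+1)$st
root of unity, in which $\eta=u^m\,du$.  Expand any holomorphic one-form as
\begin{equation*}
  \varphi=\sum_{j\geq1}\alpha_{p,j}(\varphi)\,u^{j-1}\,du.
\end{equation*}
We say that the linear functional $\alpha_{p,j}$ has \emph{weight} $j/(m+1)$.  Replacing $\eta$ by $\mu\eta$ multiplies it by
$\mu^{-j/(m+1)}$.  Over a simply connected base we always choose the roots of unity continuously.  The functionals then vary holomorphically
in holomorphic families.

The plane $\Pi$ of $Y$ is a Hodge substructure of $W_\reals$.  So the holomorphic forms in $W_\cx$ split as
\begin{equation*}
  W^{1,0}=\cx\eta\oplus E^{1,0},\quad\dim E^{1,0}=2.
\end{equation*}

\begin{definition}
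  An \emph{admissible pair} for $\cM$ is a pair $\alpha=\alpha_{p,j}$, $\alpha'=\alpha_{p',j'}$ of functionals at labeled zeros, whose common
  kernel in $W^{1,0}$ is $\cx\eta$ at every point of $\cM$.  Its \emph{weight} $w$ is the sum of the weights of $\alpha$ and $\alpha'$.
\end{definition}

\begin{prop}
  \label{prop:pairs}
  The principal strata with $3g-3+n=3$ have admissible pairs of weight $2/3$, and $\Hodd$ has one of weight $3/5$.
\end{prop}

\begin{proof}
  Let $(Y,\eta)$ be the orientation cover of a differential $q'$ in a principal stratum.  Then $W^{1,0}$ consists of the forms $\psi/\eta$,
  where $\psi$ is the pullback of an integrable holomorphic quadratic differential.  Over a zero of $q'$ there is a single point $p$, which
  is a double zero of $\eta$.  The functional $\alpha_{p,1}$ has weight $1/3$, and it annihilates $\psi/\eta$ exactly when $\psi$ vanishes
  at that zero of $q'$.

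  Choose two zeros of $q'$.  If $\psi$ vanishes at both, then the function $\psi/q'$ has at most simple poles at the remaining zeros, and no
  other poles.  We need this function to be constant.  For $(g,n)=(0,6)$ there are no remaining zeros, and for $(g,n)=(1,3)$ there is only
  one, so it is.  In genus two, the four zeros form two orbits of the hyperelliptic involution, and we choose one zero from each.  The two
  remaining zeros are then not exchanged by the involution, so again the function is constant.

  For $\Hodd$, take $\alpha_{p,1}$ and $\alpha_{p,2}$, of weights $1/5$ and $2/5$.  Since the curve is not hyperelliptic, the holomorphic
  forms which vanish to order at least two at $p$ form a one-dimensional space.
\end{proof}

Fix an admissible pair.  It restricts to a basis of the dual of $E^{1,0}$.  Let $\Phi(Y,\eta)\in\Lambda^2E^{1,0}$ be the bivector on which
$\alpha\wedge\alpha'$ takes the value one.  Up to roots of unity, $\Phi$ is continuous and nowhere zero on $\cM$, and
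\begin{equation}
  \label{eq:homogeneous}
  \Phi(Y,\mu\eta)=\mu^w\Phi(Y,\eta).
\end{equation}

\paragraph{The function $J$.}

Let $e_1,e_2$ be an orthonormal basis of $E^{1,0}$ at $X$.  In the bounded model of Siegel space, $E^{1,0}$ at $X_z$ has the basis
\begin{equation*}
  e_i(z)=e_i+\sum_jZ_{ij}(z)\,\overline{e}_j,
\end{equation*}
where $Z(z)$ is a symmetric matrix depending holomorphically on $z$.  Its singular values are $\tanh s_1$ and $\tanh s_2$, with $s_i$ as in
\S\ref{sec:eigenforms}.  The Gram matrix of this basis is $1-Z\overline{Z}$, so
\begin{equation}
  \label{eq:gram}
  \|e_1(z)\wedge e_2(z)\|_{X_z}=\frac{1}{N(z)}.
\end{equation}
Using the functionals attached to $\omega_z$, define
\begin{equation*}
  J(z)=(\alpha\wedge\alpha')\bigl(e_1(z)\wedge e_2(z)\bigr).
\end{equation*}
This is a holomorphic function on $\disk$ without zeros.

\begin{lemma}
  \label{lem:cauchy}
  If $w\leq2/3$, then for $|z|=\tanh t$,
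  \begin{equation*}
    h(z)\,|J(z)|^3\domed\frac{e^{2t}}{\ell(z)^2}.
  \end{equation*}
\end{lemma}

\begin{proof}
  The shortest saddle connection of $\omega_z$ has length $\ell(z)/\cosh t$.  The flat ball of half this radius about a zero of order $m$ is
  an embedded cone.  In the coordinate $u$, it is a disk $|u|<\rho$ with $\rho^{m+1}\comp\ell(z)e^{-t}$.  Integrating over this disk gives
  \begin{equation*}
    \frac{\pi}{j}\rho^{2j}|\alpha_{p,j}(\varphi)|^2\leq\frac{i}{2}\int_{X_z}\varphi\wedge\overline{\varphi}.
  \end{equation*}
  It follows that $\alpha\wedge\alpha'$ has norm $O((e^t/\ell(z))^w)$.  By \eqref{eq:gram}, the same bound holds for $N(z)|J(z)|$.  Since
  $e^t/\ell(z)$ is bounded below, we may replace $w$ by $2/3$ and take cubes.
\end{proof}

\paragraph{Boundary values.}

A boundary value of $J$ imposes a linear relation on the periods along every disk at which the corresponding ray accumulates.  We will see
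that there is not room for all of these relations.

For $(Y,\eta)\in\cM_1$ and $\tau\in\half$, let $Y^\tau\in\cM$ be the same surface with the form $\RE\eta+\tau\IM\eta$.  Thus $Y^i=Y$, and
$\tau\mapsto\Phi(Y^\tau)$ is a holomorphic map to the fixed vector space $\Lambda^2W_\cx$.  Call $Y$ \emph{exceptional} if some linear
functional on $\Lambda^2W_\cx$ takes the constant value one on the image of this map.

\begin{lemma}
  \label{lem:blowup}
  Suppose $J$ has a finite, nonzero nontangential limit at $e^{-2i\theta}$.  Then every point of $\cM_1$ at which $a_tr_\theta X$
  accumulates as $t\to\infty$ is exceptional.
\end{lemma}

\begin{proof}
  Let $\xi$ be the functional on $\Lambda^2W_\cx$ which first projects to $\Lambda^2E_\cx$ and then takes the coefficient of $e_1\wedge e_2$,
  with respect to the basis $e_1,e_2,\overline{e}_1,\overline{e}_2$ of $E_\cx$.  Then $\xi(e_1(z)\wedge e_2(z))=1$, so
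  \begin{equation}
    \label{eq:xiPhi}
    \xi(\Phi(X_z,\omega_z))=\frac{1}{J(z)}.
  \end{equation}
  The functional $\xi$ has Hodge norm one at $X$.  The splitting $\Pi\oplus E$ is orthogonal at every $X_z$, so $\|\xi\|_{X_z}\leq4N(z)$ by
  \eqref{eq:Nnorm}.  Comparing with \eqref{eq:gram}, we find that for every $b\in\Lambda^2E^{1,0}$ at $X_z$,
  \begin{equation}
    \label{eq:aligned}
    \|\xi\|_{X_z}\|b\|_{X_z}\leq4|\xi(b)|.
  \end{equation}

  Now let $Y_j=a_{t_j}r_\theta X\to Y$, with $t_j\to\infty$.  The form of $Y_j^\tau$ is $\mu_j(\tau)\,\omega_{z_j(\tau)}$, where
  \begin{equation*}
    \mu_j(\tau)=\frac{e^{i\theta}}{2}\left(e^{t_j}-i\tau e^{-t_j}\right)\quad\text{and}\quad
    z_j(\tau)=e^{-2i\theta}\,\frac{1+i\tau e^{-2t_j}}{1-i\tau e^{-2t_j}}.
  \end{equation*}
  For fixed $\tau$, the points $z_j(\tau)$ tend to $e^{-2i\theta}$ nontangentially, and $\mu_j(\tau)/\mu_j(i)\to1$.  Put
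  $\xi_j=\xi/\xi(\Phi(Y_j))$.  By \eqref{eq:homogeneous} and \eqref{eq:xiPhi},
  \begin{equation*}
    \xi_j(\Phi(Y_j^\tau))=\left(\frac{\mu_j(\tau)}{\mu_j(i)}\right)^w\frac{J(z_j(i))}{J(z_j(\tau))}\longrightarrow1.
  \end{equation*}

  By \eqref{eq:aligned}, the Hodge norm of $\xi_j$ at $Y_j$ is at most $4/\|\Phi(Y_j)\|$, which is bounded because $Y_j\to Y$.  Identify the
  cohomology of $Y_j$ with that of $Y$ using a period chart around $Y$.  After passing to a subsequence, $\xi_j$ then converges to a
  functional $\xi_\infty$.  We also have $\Phi(Y_j^\tau)\to\Phi(Y^\tau)$, so $\xi_\infty(\Phi(Y^\tau))=1$ for every $\tau$.
\end{proof}

\begin{lemma}
  \label{lem:fewexceptional}
  Suppose $0<w<1$.  For each $(Y,\eta)\in\cM_1$, only finitely many of the rotations $r_\phi Y$ are exceptional.
\end{lemma}

\begin{proof}
  Let $\Psi(z)$ be the value of $\Phi$ on the form $\eta+z\overline{\eta}$, for $|z|<1$.  The form of $(r_\phi Y)^\tau$ is
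  $\mu(\eta+z\overline{\eta})$, where
  \begin{equation*}
    \mu=\tfrac12e^{i\phi}(1-i\tau)\quad\text{and}\quad\mu z=\tfrac12e^{-i\phi}(1+i\tau).
  \end{equation*}
  Eliminating $\tau$ gives $\mu^{-1}=e^{-i\phi}(1+e^{2i\phi}z)$.  If $r_\phi Y$ is exceptional, it follows from \eqref{eq:homogeneous} that
  \begin{equation*}
    (1+e^{2i\phi}z)^w
  \end{equation*}
  is a linear combination of the coordinates of $\Psi(z)$.  These coordinates span a finite-dimensional space of functions which does not
  depend on $\phi$.  On the other hand, none of the binomial coefficients $\binom{w}{j}$ vanish.  By Vandermonde's determinant, the functions
  $(1+cz)^w$ for distinct $c$ are therefore linearly independent.
\end{proof}

\begin{theorem}
  \label{thm:nolimits}
  If $0<w<1$, then the set of points of $\partial\disk$ at which $J$ has a finite, nonzero nontangential limit has measure zero.
\end{theorem}

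\begin{proof}
  Otherwise, there is a $\theta$ which satisfies both the hypothesis of Lemma~\ref{lem:blowup} and the conclusion of Theorem~\ref{thm:ce}
  for the Abelian differential underlying $X$.  Since $r=0$, the set $\Sigma$ is determined by the form and the involution.  The map from
  $\cM$ to the stratum of Abelian differentials thus forgets only finite data, and it is proper and finite-to-one.

  Let $X_1,\dots,X_l\in\cM_1$ be the points with the same image as $X$.  For every $\phi$, the ray $a_tr_\theta X$ accumulates in $\cM_1$ at
  one of the points $r_\phi X_i$.  This point is exceptional by Lemma~\ref{lem:blowup}.  So some $X_i$ has infinitely many exceptional
  rotations, contradicting Lemma~\ref{lem:fewexceptional}.
\end{proof}

\section{Limit sets in rank three}
\label{sec:proof}

We now combine the estimates of the last three sections.

\begin{theorem}
  \label{thm:rankthree}
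  Suppose that $k=3$ and $r=0$, and that $\cM$ has an admissible pair of weight at most $2/3$.  If $q$ is a formal eigenform, then
  $S(I)=\infty$ for every arc $I$.
\end{theorem}

\begin{proof}
  Suppose $S(I)<\infty$, and let constants depend on $I$.  Take $t\geq1$ with $e^t\ell(X)\geq1$.  For $L\geq1$ and $0<\epsilon\leq1$, let
  \begin{equation*}
    \Theta=\{\zeta\in I:|J(\zeta\tanh t)|\geq L\text{ and }\ell(\zeta\tanh t)\geq\epsilon\}.
  \end{equation*}
  By Lemma~\ref{lem:cauchy}, we have $h(\zeta\tanh t)\leq T$ for $\zeta\in\Theta$, where
  \begin{equation*}
    T=C\epsilon^{-2}L^{-3}e^{2t}.
  \end{equation*}
  If $T<1$, then $\Theta$ is empty, since $h\geq1$.  Otherwise Theorem~\ref{thm:growth} allows us to apply Lemma~\ref{lem:pigeonhole} with
  $\nu\domed\epsilon^{-8}T$.  In either case,
  \begin{equation*}
    |\Theta|^2\domed\epsilon^{-10}L^{-3}.
  \end{equation*}
  Taking $\epsilon=L^{-1/5}$ and using Lemma~\ref{lem:nondivergence} for the directions with $\ell<\epsilon$, we obtain
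  \begin{equation*}
    |\{\zeta\in I:|J(\zeta\tanh t)|\geq L\}|\domed L^{-1/2}+L^{-\kappa/5},
  \end{equation*}
  uniformly in $t$.  Hence for $0<p<\min(1/2,\kappa/5)$,
  \begin{equation}
    \label{eq:hardy}
    \sup_{0<\rho<1}\int_I|J(\rho\zeta)|^p\,|d\zeta|<\infty.
  \end{equation}

  By Fubini's theorem, the radial integrals $\int_0^1|J(\rho\zeta)|^p\,d\rho$ are bounded on a subset of $I$ of positive measure.  Choose two
  density points of this subset, and let $D$ be the open sector over the subarc of $I$ between them.  Together with \eqref{eq:hardy}, this
  shows that $D$ is exhausted by domains bounded by rectifiable Jordan curves, along which $\int|J|^p|dz|$ is uniformly bounded.  That is,
  $J$ belongs to the Smirnov class $E^p(D)$.  By \cite[Theorem~10.3]{duren}, a function in this class which is not identically zero has a
  finite, nonzero nontangential limit almost everywhere on $\partial D$.  This contradicts Theorem~\ref{thm:nolimits}.
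\end{proof}

\paragraph{Proof of Theorem~\ref{thm:equivalence}.}

Proposition~\ref{prop:pAeigenform} shows that (1) implies (2), and that the trace of any hyperbolic element generates the field of $q$.
Suppose (2) holds.  Then $S(I)=\infty$ for every arc $I$.  In the small case this is Proposition~\ref{prop:small}, and in the rank three case
it follows from Proposition~\ref{prop:pairs} and Theorem~\ref{thm:rankthree}.  Lemma~\ref{lem:reduction} now gives (3) and the divergence of
the series.  Finally, (3) implies (1), because a nonelementary Fuchsian group contains hyperbolic elements.
\qed

\medskip

A finitely generated Fuchsian group whose limit set is the whole circle is a lattice, so this also completes the proof of
Theorem~\ref{thm:main}.

\begin{remark}
  On the hyperelliptic genus three forms with a single zero, $\alpha_{p,2}$ vanishes identically.  The lightest admissible pair is then
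  $\alpha_{p,1},\alpha_{p,3}$, of weight $4/5$.  Theorems~\ref{thm:growth} and \ref{thm:nolimits} hold there with the same proofs, but
  Lemma~\ref{lem:cauchy} does not apply, and we obtain no conclusion about limit sets.
\end{remark}

\section{Applications to trace fields and billiards}
\label{sec:applications}

In this section, we derive the remaining statements of the introduction.

\paragraph{Infinite generation.}

A Veech group is never cocompact \cite{veech}, so a lattice Veech group contains parabolic elements.  By \cite{hl}, a Veech group which
contains both hyperbolic and parabolic elements has a totally real trace field.  By \cite{efw}, each genus contains only finitely many closed
$\SLtwoR$-orbits of unit area Abelian differentials whose trace field has degree greater than two.  Combining these facts with
Theorem~\ref{thm:equivalence} gives:

\begin{cor}
  \label{cor:infinite}
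  Let $q$ be a formal eigenform with cubic field $K$, in one of the spaces of Theorem~\ref{thm:equivalence}.  Outside of finitely many
  ${\rm GL}_2^+\reals$-orbits in moduli space, $\Gamma(q)$ is infinitely generated.  If $K$ is not totally real, then $\Gamma(q)$ is always
  infinitely generated, and it has no parabolic elements.
\end{cor}

\paragraph{Existence of formal eigenforms.}

In the rank three case, the only restriction on the field is \eqref{eq:degree}.

\begin{prop}
  \label{prop:dense}
  Suppose $k=3$ and $r=0$, and let $K\subset\reals$ be a number field of degree $m\leq3$.  Then formal eigenforms with field $K$ are dense in
  $\cM$.
\end{prop}

\begin{proof}
  Give $K^2$ the rational symplectic form $\Tr^K_\ratls\det(\cdot,\cdot)$, and give $\ratls^{6-2m}$ the standard one.  Their orthogonal sum
  is isomorphic to $V$, because rational symplectic spaces are classified by their dimension.  The space $K^2\otimes\cx$ is an orthogonal sum
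  of Galois conjugate planes, one for each embedding of $K$.  The given real embedding thus yields a symplectic plane
  $\Pi_0\subset V_\reals$ with field of definition $K$ and with orthogonal conjugates.

  The translates of $\Pi_0$ by $\Sp(V)$ have the same properties.  They are dense among all symplectic planes, since $\Sp(V)$ is dense in
  $\Sp(V_\reals)$.  The proposition now follows from period coordinates.
\end{proof}

\paragraph{Proof of Corollary~\ref{cor:fields}.}

In genus two we have $k\leq3$, so the bound on the degree follows from Proposition~\ref{prop:pAeigenform} and \eqref{eq:degree}.  For the
converse, apply Proposition~\ref{prop:dense} to the principal stratum in genus two and to $\Hodd$.  By Theorem~\ref{thm:equivalence}, the
resulting surfaces have affine pseudo-Anosov maps.  Each of these has trace field $K$ by Proposition~\ref{prop:pAeigenform}.
\qed

\paragraph{Proof of Corollary~\ref{cor:AY}.}

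The Arnoux-Yoccoz surface is hyperelliptic.  It is the orientation cover of a quadratic differential $q$ on the sphere with two simple zeros
and six simple poles; see \cite{hlm}.  Affine maps commute with the hyperelliptic involution, so its Veech group, taken modulo $\pm1$, is
$\Gamma(q)$.  This group contains the Arnoux-Yoccoz map, whose trace field is generated by the real root of $x^3+x^2+x-1$.  The other two
roots are not real.  The claim follows from Theorem~\ref{thm:equivalence} and Corollary~\ref{cor:infinite}, with $(g,n)=(0,6)$.
\qed

\paragraph{Proof of Theorem~\ref{thm:table}.}

Stretching the table vertically conjugates its Veech group, so we may assume that $y$ is the dual basis of $x$ up to sign.  In particular, the
$y_i$ are distinct.  The double of $P$ is a sphere carrying a quadratic differential $q$ with six simple poles and two simple zeros.  Its
orientation cover $(X,\omega)$ is the unfolding of $P$, which consists of four copies of the table.

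As the side lengths vary, the real part of each period of $\omega$ is an integral linear function of $x$, and the imaginary part is an
integral linear function of $y$.  So there are linear maps $A,B\colon\ratls^3\to V$ with $\RE\omega=Ax$ and $\IM\omega=By$.  Computing the
area of $X$ gives
\begin{equation*}
  \langle Ax,By\rangle=4(x_1y_1+x_2y_2+x_3y_3)
\end{equation*}
on an open set of side lengths, and hence identically.  The unfolding has an orientation-reversing symmetry which fixes $\RE\omega$ and
negates $\IM\omega$.  It follows that the images of $A$ and $B$ are isotropic.

The plane $\Pi$ is defined over $K$, and $\Pi^\sigma$ is spanned by $Ax^\sigma$ and $By^\sigma$.  Duality of the bases says that the matrix
$(y_i^\sigma)$ is, up to sign, the inverse transpose of $(x_i^\sigma)$.  Thus
\begin{equation*}
  \sum_ix_i^\sigma y_i^{\sigma'}=0\quad\text{whenever }\sigma\neq\sigma'.
\end{equation*}
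The three planes $\Pi^\sigma$ are therefore pairwise orthogonal, and $q$ is a formal eigenform with field $K$.

By Theorem~\ref{thm:equivalence}, the limit set of $\Gamma(q)$ is the whole circle.  The covering involution is the hyperelliptic involution
of $X$, so $\Gamma(P)=\Gamma(q)$ as in the previous proof.  The last statement of the theorem follows from Corollary~\ref{cor:infinite}.
\qed

\end{document}
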